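\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\hh}{\mathsf h}
\newcommand{\PP}{\mathsf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\bL}{\mathbf L}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\dist}[1]{\|#1\|_{\TT}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\title[Fractional powers of primes on nilpotent groups]{Pointwise Ergodic Theorems Along Fractional Powers of Primes on Nilpotent Groups of Every Step}
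\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T_1,\dots,T_k$ be measure-preserving transformations that generate a nilpotent group of any step, or more generally a group of polynomial growth, and let $c_1,\dots,c_k>0$ be distinct nonintegers. For $f\in L^p(X)$, $1<p<\infty$, the averages
\[
A_Nf(x):=\frac1N\sum_{n=1}^N\Lambda(n)
f\bigl(T_k^{\floor{n^{c_k}}}\cdots T_1^{\floor{n^{c_1}}}x\bigr)
\]
satisfy a maximal inequality and converge almost everywhere to $\PP_1\cdots\PP_kf$, where $\PP_i$ is the projection onto the $T_i$-invariant functions. The main ingredient is a Weyl inequality for nilpotent groups of every step. It bounds an average of words $U_1^{m_1}\cdots U_k^{m_k}$ in unitary operators by a power of the supremum of the corresponding abelian exponential sum, provided that the weight is suitably spread out. This inequality fails for metabelian groups. The same method shows that the M\"obius-weighted averages tend to zero almost everywhere, faster than any negative power of $\log N$.
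\end{abstract}

\maketitle

\section{Introduction}

Bourgain \cite{Bou89} proved that ergodic averages along an integer polynomial converge almost everywhere for functions in $L^p$, $p>1$. Wierdl \cite{Wie88} obtained the same range of $p$ along the primes, and Nair \cite{Nai93} treated polynomials at prime arguments.

For noninteger $c>1$, convergence along $\floor{n^c}$ goes back to Wierdl's thesis \cite{Wie89}; see \cite{BKQW} for Hardy field sequences. O'Keeffe \cite{OK} proved the corresponding result for several commuting transformations whose iterates grow at distinct rates. At prime arguments, mean convergence for commuting transformations was studied in \cite{BKMST}. Pointwise convergence along $\floor{p^c}$ was shown for $1<c<4/3$ by Bahnson, Daskalakis, Dohadwala and Shah \cite{BDDS}, and recently for every noninteger $c>1$ by Fragkos \cite{Fra26}.

These theorems concern abelian groups, and their proofs rest on the Fourier transform. For arbitrary transformations $T_1,T_2$, even the means of $f(T_2^{\floor{n^{c_2}}}T_1^{\floor{n^{c_1}}}x)$ tested against a bounded function can diverge \cite{FLW}. The Furstenberg--Bergelson--Leibman conjecture \cite{BL} predicts that, for polynomial iterates, nilpotency is enough for pointwise convergence. Norm convergence in that setting is a theorem of Walsh \cite{Wal}. Ionescu, Magyar, Mirek and Szarek \cite{IMMS} proved pointwise convergence for one function and groups of step two. They identify the lack of a suitable Weyl inequality as the obstacle in step three and higher.

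We prove a pointwise theorem along fractional powers of primes in every step. Let $T_1,\dots,T_k$ be invertible measure-preserving transformations of a $\sigma$-finite space $(X,\nu)$, and put
\[
A_Nf(x):=\frac1N\sum_{n=1}^N\Lambda(n)f\bigl(T_k^{\floor{n^{c_k}}}\cdots T_1^{\floor{n^{c_1}}}x\bigr),
\qquad
B_Nf(x):=\frac1N\sum_{n=1}^Nf\bigl(T_k^{\floor{n^{c_k}}}\cdots T_1^{\floor{n^{c_1}}}x\bigr).
\]
We write $\PP_i$ for the mean ergodic projection onto the $T_i$-invariant functions. A group is virtually nilpotent if it has a normal nilpotent subgroup of finite index. For finitely generated groups this is equivalent to polynomial growth \cite{Gro}.

\begin{theorem}\label{t:main}
Let $c_1,\dots,c_k>0$ be distinct nonintegers and let $1<p<\infty$. Suppose that $T_1,\dots,T_k$ generate a virtually nilpotent group. Then, for every $f\in L^p(X)$,
\[
\Bigl\|\sup_N|A_Nf|\Bigr\|_{L^p(X)}+\Bigl\|\sup_N|B_Nf|\Bigr\|_{L^p(X)}\lesssim\|f\|_{L^p(X)},
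\]
and both $A_Nf$ and $B_Nf$ converge to $\PP_1\PP_2\cdots\PP_kf$, almost everywhere and in $L^p(X)$. The implied constant depends only on $p$, on the exponents, and on the step and index of a normal nilpotent subgroup.
\end{theorem}

The exponents may come in any order, and the $T_i$ need not be distinct. The case $k=1$, $c_1>1$ is the convergence theorem of \cite{Fra26}. We know of no earlier pointwise theorem of this kind along fractional powers for a nonabelian group, even for the Heisenberg group and without the prime weight.

\begin{corollary}\label{c:primes}
Under the same hypotheses, with $p_j$ the $j$-th prime,
\[
\lim_{J\to\infty}\frac1J\sum_{j=1}^Jf\bigl(T_k^{\floor{p_j^{c_k}}}\cdots T_1^{\floor{p_j^{c_1}}}x\bigr)=\PP_1\cdots\PP_kf(x)
\]
for almost every $x$. If $\nu(X)=1$ and at least one $T_i$ is ergodic, the limit is $\int f\,d\nu$.
\end{corollary}

Ter\"av\"ainen's question on M\"obius weights, answered for one transformation in \cite{Fra26}, also has a positive answer in this generality. Let $M_Nf$ be defined as $A_Nf$, with $\mu$ in place of $\Lambda$.

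\begin{theorem}[M\"obius-weighted convergence]\label{t:mobius}
Under the hypotheses of Theorem~\ref{t:main}, for every $A>0$,
\[
\Bigl\|\sup_{N\ge2}(\log N)^A|M_Nf|\Bigr\|_{L^p(X)}\lesssim_A\|f\|_{L^p(X)}.
\]
In particular, $(\log N)^AM_Nf\to0$ almost everywhere for every $A>0$.
\end{theorem}

\subsection{Methods and organization}

The main new ingredient is an operator inequality. Fix $r\in\N$ and $\sigma\in(0,1]$. Let $K,M\ge1$, and let $\bM=(M_1,\dots,M_k)$ satisfy $M\le M_i\le M^{1/\sigma}$. We say that $\omega:\Z^k\to\mathbb C$ is \emph{$K$-spread at scale $\bM$} if it is supported in $\prod_i[-M_i,M_i]$ and
\begin{equation}\label{e:spread}
\|\omega\|_{\ell^1}\le1,\qquad
\bigl\||\omega|^{*r}\bigr\|_{\ell^2}^2\le\frac K{M_1\cdots M_k}.
\end{equation}
Here $|\omega|^{*r}$ is the $r$-fold convolution of $|\omega|$. If $r$ is large, the size of the support of $\omega$ may be a small power of the volume of the box.

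\begin{theorem}[Nilpotent Weyl inequality]\label{t:weyl}
Let $U_1,\dots,U_k$ be unitary operators on a Hilbert space. Suppose that the group they generate has a normal nilpotent subgroup of step at most $s$ and index $q_0$. There is $\kappa=\kappa(k,r,s,\sigma)>0$ such that, whenever $\omega$ is $K$-spread at scale $\bM$,
\[
\Bigl\|\sum_{m\in\Z^k}\omega(m)U_1^{m_1}\cdots U_k^{m_k}\Bigr\|
\lesssim_{k,r,s,\sigma,q_0}K\bigl(\|\widehat\omega\|_{L^\infty(\TT^k)}+M^{-1}\bigr)^\kappa .
\]
\end{theorem}

Thus only abelian exponential sums have to be estimated, whatever the step. We prove Theorem~\ref{t:weyl} by induction on $s$. If the central character of a representation is close to a rational with small denominator, we restrict to short progressions and lower the step. Otherwise, an uncertainty principle in a single Heisenberg subgroup shows that most matrix coefficients are small. To use this we need a convolution power of $|\omega|$ to have bounded density modulo the center, and that is supplied by the same uncertainty principle one step lower.

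High powers of $T^*T$ and descent along the central series are used in \cite{IMW,IMMS}. The principle that a bounded density has small norm in a large representation is due to Sarnak and Xue \cite{SX} and Gowers \cite{Gow}. In deducing Theorem~\ref{t:main} we remove one transformation at a time, as Dunford \cite{Dun} and Zygmund \cite{Zyg} did for multiparameter averages, and we use the bootstrapping argument of \cite{NSW,DR}. Our treatment of the weights $\Lambda$ and $\mu$ in the abelian sums follows \cite{Fra26}.

Section~\ref{sec:notation} fixes notation and states the arithmetic results that we quote. Section~\ref{sec:sums} estimates the abelian exponential sums, and Section~\ref{sec:weyl} proves Theorem~\ref{t:weyl}. Section~\ref{sec:main} proves the main theorem. The final section treats the M\"obius weight and discusses the limits of the method.

\section{Notation}\label{sec:notation}

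\subsection{General conventions}

We write $e(t)=e^{2\pi it}$ and $[N]=\{1,\dots,N\}$. The distance from $t$ to $\Z$ is $\dist t$, and $\EE$ denotes an average over a finite set. Points of $\TT^k$ are represented in $[-\frac12,\frac12)^k$, and $\widehat\omega(\xi)=\sum_m\omega(m)e(-m\cdot\xi)$. Implied constants may depend on $k,r,s,\sigma,q_0,p$ and the $c_i$, and on $A$ in estimates that hold for all $A$. The positive exponents $\delta$ and $\kappa$ have the same dependence and may decrease from line to line. We abbreviate
\[
a(n):=\bigl(\floor{n^{c_1}},\dots,\floor{n^{c_k}}\bigr),\qquad U^m:=U_1^{m_1}\cdots U_k^{m_k}.
\]
With $U_if=f\circ T_i$ we have $B_N=\EE_{n\in[N]}U^{a(n)}$.

For finitely supported functions on a group, put $f*g(x)=\sum_yf(y)g(y^{-1}x)$ and $f^*(x)=\overline{f(x^{-1})}$. For a unitary representation $\pi$, put $\pi(f)=\sum_xf(x)\pi(x)$. Commutators are $[x,y]=x^{-1}y^{-1}xy$.

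\subsection{Free nilpotent groups}

Consider integer polynomials in noncommuting variables $X_1,\dots,X_k$, modulo monomials of length greater than $s$. Let $\Gamma_s$ be the multiplicative group generated by $t_i=1+X_i$. For a word $w=w_1\cdots w_\ell$ in the letters $1,\dots,k$, put
\[
X_w=X_{w_1}\cdots X_{w_\ell},\qquad M^w=M_{w_1}\cdots M_{w_\ell},\qquad
z_w=[\cdots[t_{w_1},t_{w_2}],\dots,t_{w_\ell}].
\]
By the theorem of Magnus \cite[Chapter 5]{MKS}, $\Gamma_s$ is the free $s$-step nilpotent group on $t_1,\dots,t_k$. The kernel $Z_s$ of the truncation $\Gamma_s\to\Gamma_{s-1}$ is central and is generated by the $z_w$ with $|w|=s$. For such $w$, the element $z_w-1$ is the iterated Lie bracket of $X_{w_1},\dots,X_{w_s}$.

The map $z\mapsto z-1$ identifies $Z_s$ with a lattice. This lattice is a direct sum of sublattices, each generated by the $z_w$ with $w$ running over the rearrangements of one word. Choosing a basis of each summand, we obtain a basis $\zeta_1,\dots,\zeta_D$ of $Z_s$ and words $w(1),\dots,w(D)$, such that $\zeta_b$ is a product of elements $z_w^{\pm1}$ with $w$ a rearrangement of $w(b)$. For $M_1,\dots,M_k\ge1$ define
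\[
W_s:=\prod_{b=1}^DM^{w(b)},\qquad V_s:=W_1\cdots W_s,\qquad
\cQ_s(\lambda):=\Bigl\{1+\sum_wx_wX_w\in\Gamma_s:\ |x_w|\le\lambda M^w\Bigr\}.
\]
In particular, $\Gamma_1=\Z^k$ and $V_1=M_1\cdots M_k$.

\begin{lemma}\label{l:boxes}
The following statements hold uniformly in $M_1,\dots,M_k\ge1$.
\begin{enumerate}
\item[(i)] Products and inverses of elements of $\cQ_s(\lambda)$ lie in $\cQ_s(O_\lambda(1))$, when the number of factors is bounded.
\item[(ii)] If $1\le|w|\le s$ and $|n|\le M^w$, then $z_w^n\in\cQ_s(O(1))$.
\item[(iii)] If $\prod_b\zeta_b^{n_b}\in\cQ_s(\lambda)$, then $|n_b|\lesssim_\lambda M^{w(b)}$ for all $b$.
\item[(iv)] We have $|\cQ_s(\lambda)|\lesssim_\lambda V_s$. There is $\lambda_0=O(1)$ such that the image of $\cQ_s(\lambda_0)$ in $\Gamma_{s-1}$ has at least $V_{s-1}$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $M^{ww'}=M^wM^{w'}$ and the geometric series for the inverse.

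Say that $y$ has type $w$ if every monomial of $y-1$ contains each letter at least as often as $w$ does. The elements of type $w$ form a group. By induction $z_w$ has type $w$, since
\[
[x,y]-1=x^{-1}y^{-1}\bigl((x-1)(y-1)-(y-1)(x-1)\bigr).
\]
If $y$ has type $w$, then every monomial $X_{w'}$ of $(y-1)^j$ satisfies $M^{w'}\ge(M^w)^j$. The expansion $y^n=\sum_j\binom nj(y-1)^j$ gives $y^n\in\cQ_s(O_y(1))$ for $|n|\le M^w$. This proves (ii).

For (iii), note that $n_b$ is a fixed linear combination of the coefficients $x_w$ with $w$ a rearrangement of $w(b)$.

By (i) and (iii), the fibers of $\cQ_s(\lambda)\to\cQ_{s-1}(\lambda)$ have $O_\lambda(W_s)$ elements, so the upper bound in (iv) follows by induction. For the lower bound, read each basis element $\zeta_b$ of each $Z_\ell$, $\ell<s$, as a product of commutators in $\Gamma_s$. It has type $w(b)$. The ordered products of the powers $\zeta_b^{n_b}$, with $0\le n_b\le M^{w(b)}$, therefore lie in $\cQ_s(O(1))$, and their images in $\Gamma_{s-1}$ are distinct.
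\end{proof}

We regard a function $\omega$ on $\Z^k$ as a function on $\Gamma_s$ through the injection $m\mapsto t^m:=t_1^{m_1}\cdots t_k^{m_k}$. If $\omega$ is spread at scale $\bM$, it is then supported in $\cQ_s(O(1))$.

\subsection{Cram\'er approximants and short-interval uniformity}

Fix $\theta\in(5/8,1)$. For large $Y$ and $J=(Y,Y+Y^\theta]$, let $W$ be the product of the primes up to $\exp((\log Y)^{1/10})$, and put
\[
\Lambda_J(n):=\frac W{\varphi(W)}\mathbf 1_{(n,W)=1}.
\]
We quote two results, both in the form used in \cite{Fra26}. The first is the polynomial case of \cite[Theorem 1.1]{MSTT}. For fixed $d$ and every $A>0$,
\begin{equation}\label{e:mstt}
\Bigl|\sum_{n\in J}(\Lambda-\Lambda_J)(n)e(P(n))\Bigr|+\Bigl|\sum_{n\in J}\mu(n)e(P(n))\Bigr|\lesssim_{A,d,\theta}Y^\theta(\log Y)^{-A},
\end{equation}
uniformly over real polynomials $P$ of degree at most $d$.

The second is the fundamental lemma of sieve theory \cite[Lemma 4.2]{KMTT}. There are $\lambda_d\in[-1,1]$, supported on $d\le\exp((\log Y)^{3/10})$, such that
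\begin{equation}\label{e:sieve}
\EE_{n\in J}\Bigl|\Lambda_J(n)-\frac W{\varphi(W)}\sum_{d\mid n}\lambda_d\Bigr|
+\Bigl|\frac W{\varphi(W)}\sum_d\frac{\lambda_d}d-1\Bigr|\lesssim\exp\bigl(-(\log Y)^{1/5}\bigr).
\end{equation}

\section{Analytic input for fractional power orbits}\label{sec:sums}

For $\beta\in\R^k$ put
\[
\phi_\beta(t):=\sum_{i=1}^k\beta_it^{c_i},\qquad F(\beta):=\max_i|\beta_i|N^{c_i},
\]
and let $c_-=\min_ic_i$ and $c_+=\max_ic_i$. The terms of $\phi_\beta$ may cancel, so we start with a sublevel estimate.

\begin{lemma}\label{l:sublevel}
If $\beta\neq0$ and $0<\eta<1$, then $\{t\in(0,N]:|\phi_\beta(t)|\le\eta F(\beta)\}$ is a union of $O(1)$ intervals, each of length $O(\eta^\delta N)$.
\end{lemma}

\begin{proof}
We rescale so that $N=F(\beta)=1$. By Descartes' rule of signs, $\phi_\beta\pm\eta$ has at most $k$ positive zeros, which bounds the number of intervals. Let one of them have length $\ell$ and midpoint $u\ge\ell/2$. It contains the points $u\varrho^h$, $0\le h<k$, where $\varrho=1+\ell/(4k)$. The numbers $\varrho^{c_i}$ are separated by $\gtrsim\ell$. Inverting a Vandermonde matrix gives $|\beta_i|u^{c_i}\lesssim\eta\ell^{1-k}$ for all $i$. Hence $\ell^{c_++k-1}\lesssim\eta$.
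\end{proof}

\begin{lemma}\label{l:smooth}
There is $\delta>0$ such that, whenever $|\beta_i|\le2N$ for all $i$, $I\subset(0,N]$ is an interval and $1\le d\le N^\delta$,
\[
\Bigl|\int_Ie(\phi_\beta(t))\,dt\Bigr|\lesssim N(1+F(\beta))^{-\delta},\qquad
\sum_{n\in I,\ d\mid n}e(\phi_\beta(n))=\frac1d\int_Ie(\phi_\beta(t))\,dt+O(N^{1-\delta}).
\]
\end{lemma}

\begin{proof}
Write $\phi=\phi_\beta$ and $F=F(\beta)$. Since no $c_i$ is an integer, for each fixed $j\ge1$ we have $t^j\phi^{(j)}(t)=\phi_{\beta'}(t)$ with $F(\beta')\sim F$.

For the first estimate we may assume $F>1$. Lemma~\ref{l:sublevel} shows that $|\phi'|\gtrsim F^{1/2}/N$ outside $O(1)$ intervals of total length $O(NF^{-\delta})$. As $\phi''$ has $O(1)$ zeros, the first derivative test applies on the remainder.

If $F\le N^{1/2}$, the second estimate follows by comparing the sum with the integral, because $\phi$ has total variation $O(F)$ on $(0,N]$. If $F>N^{1/2}$, the integral is $O(N^{1-\delta})$, and we must show the same for the sum. Choose $2\le j\lesssim1$ with $N^{j-3/2}<F\le N^{j-1/2}$. Let $\tau>0$ be small and let $d\le N^\tau$. We discard the points with $t\le N^{1-\tau}$ or $|t^j\phi^{(j)}(t)|\le N^{-\tau}F$. By Lemma~\ref{l:sublevel} this costs $O(N^{1-\delta\tau})$ and leaves $O(1)$ intervals. On each of them $g(u)=\phi(du)$ satisfies $\lambda\le|g^{(j)}|\le h\lambda$, where
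\[
N^{-3/2-\tau}\lesssim\lambda\lesssim N^{-1/2+j\tau},\qquad h\lesssim N^{(j+1)\tau}.
\]
With $L=2^{j-1}\ge2$, van der Corput's derivative test \cite[Theorem 5.13]{Tit} bounds the sum by
\[
h^{2/L}N\lambda^{1/(2L-2)}+N^{1-2/L}\lambda^{-1/(2L-2)}\lesssim N^{1-1/(4L-4)+O(\tau)}.
\]
It remains to take $\tau$ small enough.
\end{proof}

\begin{proposition}\label{p:sums}
There is $\delta>0$ such that, for all $N\ge2$ and $\xi\in\TT^k$,
\begin{equation}\label{e:decay}
\bigl|\EE_{n\in[N]}e(\xi\cdot a(n))\bigr|\lesssim\Bigl(1+\max_iN^{c_i}\dist{\xi_i}\Bigr)^{-\delta}+N^{-\delta}.
\end{equation}
Moreover, for $w\in\{\Lambda-1,\mu\}$ and every $A>0$,
\begin{equation}\label{e:weights}
\sup_{\xi\in\TT^k}\bigl|\EE_{n\in[N]}w(n)e(\xi\cdot a(n))\bigr|\lesssim_A(\log N)^{-A}.
\end{equation}
\end{proposition}

\begin{proof}
For $|\xi_i|\le1/2$, the truncated Fourier series of $e(-\xi_i\{y\})$ reads
\[
e(-\xi_i\{y\})=\sum_{|l|\le N}b_l(\xi_i)e(ly)+O\Bigl(\min\Bigl(1,\frac1{N\dist y}\Bigr)\Bigr),\qquad|b_l(\xi_i)|\lesssim\frac1{1+|l|}.
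\]
By Lemma~\ref{l:smooth} and the Erd\H os--Tur\'an inequality, $(n^{c_i})_{n\in[N]}$ has discrepancy $O(N^{-\delta})$ modulo $1$. So the error term, at $y=n^{c_i}$, has mean $O(N^{-\delta})$. Multiplying the $k$ expansions gives
\begin{equation}\label{e:floors}
e(\xi\cdot a(n))=\sum_{|l_1|,\dots,|l_k|\le N}\gamma_l\,e(\phi_{\xi+l}(n))+\mathcal E(n),\qquad
\sum_l|\gamma_l|\lesssim(\log N)^k,\quad\EE_{n\in[N]}|\mathcal E(n)|\lesssim N^{-\delta}.
\end{equation}

If $F(\xi)\le N^{c_-/2}$, then $|\xi_i|\le N^{-c_-/2}$ for all $i$. We may then drop the integer parts, and \eqref{e:decay} follows from Lemma~\ref{l:smooth}. Otherwise $F(\xi+l)\ge F(\xi)>N^{c_-/2}$ for every $l\in\Z^k$, and \eqref{e:decay} follows from \eqref{e:floors} and the same lemma.

By \eqref{e:floors}, it suffices to prove \eqref{e:weights} with the phase $\phi=\phi_\beta$, $|\beta_i|\le2N$, in place of $\xi\cdot a$. Let $\delta\le1/10$ be as in Lemma~\ref{l:smooth} and put $\theta=1-\delta/2$. Apart from $O(N^\theta)$ integers, $[N]$ is a disjoint union of $O(N^{\delta/2})$ intervals $J=(Y,Y+Y^\theta]$ with $Y\ge N^{1/2}$. On each $J$, a Taylor polynomial of sufficiently large fixed degree approximates $\phi$ to within $O(1/N)$. Thus \eqref{e:mstt} settles the case $w=\mu$, and allows us to replace $\Lambda$ by $\Lambda_J$ on $J$.

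Next we replace $\Lambda_J$ by the divisor sum in \eqref{e:sieve}, and apply Lemma~\ref{l:smooth} for each $d$. Since $d$ and $W/\varphi(W)$ are at most $N^{o(1)}$, this gives
\[
\sum_{n\in J}\Lambda_J(n)e(\phi(n))=\int_Je(\phi(t))\,dt+O\bigl(Y^\theta e^{-(\log Y)^{1/5}}+N^{1-\delta+o(1)}\bigr).
\]
The integral equals $\sum_{n\in J}e(\phi(n))+O(N^{1-\delta})$. Summing over $J$ completes the proof.
\end{proof}

\section{Controlling nilpotent averages via abelian exponential sums}\label{sec:weyl}

We begin with the uncertainty principle. Its second half is a standard argument of Vinogradov; compare \cite[Lemma 3.2]{GT}.

\begin{lemma}\label{l:heis}
Let $G_1,G_2$ be unitary operators with $[G_1,G_2]=e(\alpha)I$, and let $v,v'$ be unit vectors. Suppose that $P,Q\in\N$ and
\[
\EE_{0\le a<P}\EE_{0\le b<Q}\bigl|\langle G_1^aG_2^bv,v'\rangle\bigr|^2\ge\eta>0 .
\]
Then either $\min(P,Q)\lesssim\eta^{-1}$, or there is an integer $1\le q\lesssim\eta^{-1}$ with $\dist{q\alpha}\lesssim\eta^{-2}/(PQ)$.
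\end{lemma}

\begin{proof}
Write $G_1=\int_\TT e(t)\,dE(t)$, and divide $\TT$ into $P$ arcs $\Delta$ of length $1/P$. For a complex measure $\varsigma$ on $\TT$, majorizing the average in $a$ by a Fej\'er weight gives
\[
\EE_{0\le a<P}\Bigl|\int e(at)\,d\varsigma(t)\Bigr|^2\lesssim\iint\min\bigl(1,(P\dist{t-t'})^{-2}\bigr)\,d|\varsigma|(t)\,d|\varsigma|(t')\lesssim\sum_\Delta|\varsigma|(\Delta)^2.
\]
Take $\varsigma=\langle E(\cdot)G_2^bv,v'\rangle$. The commutation relation gives $G_2^{-b}E(\Delta)G_2^b=E(\Delta-b\alpha)$, and therefore
\[
|\varsigma|(\Delta)\le\|E(\Delta-b\alpha)v\|\,\|E(\Delta)v'\|.
\]
Since $\sum_\Delta\|E(\Delta)v'\|^2=1$, some $\Delta$ satisfies $\EE_b\|E(\Delta-b\alpha)v\|^2\gtrsim\eta$. Writing this as an integral against the spectral measure of $v$, we find an arc of length $1/P$ that contains $b\alpha$ for $\gtrsim\eta Q$ values of $0\le b<Q$.

Assume that $P$ and $Q$ exceed a large multiple of $1/\eta$. Two of these values of $b$ differ by some $1\le q\lesssim1/\eta$, and then $\varepsilon:=\dist{q\alpha}\le1/P$. We may assume $\varepsilon>0$. Within a residue class modulo $q$, the point $b\alpha$ advances in steps of length $\varepsilon$. It passes through the arc $O(1+\varepsilon Q/q)$ times, and each passage takes $O(1/(P\varepsilon))$ steps. Summing over the classes,
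\[
\eta Q\lesssim\frac q{P\varepsilon}+\frac QP .
\]
The last term can be absorbed on the left, and the lemma follows.
\end{proof}

Let $s\ge2$ and let $\xi:Z_s\to\TT$ be a homomorphism. A representation $\pi$ of $\Gamma_s$ has \emph{central character} $\xi$ if $\pi(z)=e(\xi(z))I$ for all $z\in Z_s$. The \emph{height} $H(\xi)$ is the least $R\ge1$ for which there is an integer $1\le q\le R$ with
\begin{equation}\label{e:height}
\dist{q\xi(z_w)}\le R/M^w\qquad\text{for all words $w$ of length }s .
\end{equation}
Condition \eqref{e:height} implies $\dist{q\xi(\zeta_b)}\lesssim R/M^{w(b)}$ for each $b$. Multiplication by $q$ preserves the Haar probability measure on the dual group $\widehat{Z_s}\cong\TT^D$. Hence
\begin{equation}\label{e:measure}
\bigl|\{\xi:H(\xi)\le R\}\bigr|\lesssim R^{D+1}/W_s .
\end{equation}

The two parts of the next lemma are proved together. It uses no cancellation in $\omega$.

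\begin{lemma}\label{l:flat}
Let $\omega$ be $K$-spread at scale $\bM$, and let $\hh_s:=|\omega|^**|\omega|$, with the convolution taken on $\Gamma_s$.
\begin{enumerate}
\item[(a)] For every $s\ge1$ there is $r_s=O(1)$ such that $\|\hh_s^{*r_s}\|_{\ell^\infty(\Gamma_s)}\lesssim K^{O(1)}/V_s$.
\item[(b)] If $s\ge2$ and $\pi$ is a unitary representation of $\Gamma_s$ with central character $\xi$, then
\[
\|\pi(\omega)\|\lesssim K\min(H(\xi),M)^{-\kappa}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $s=1$, part (a) holds with $r_1=r$, by \eqref{e:spread} and the Cauchy--Schwarz inequality. Let $s\ge2$, assume (a) for $s-1$, and put $\ell=r_{s-1}$. The push-forward of $\hh_s^{*\ell}$ to $\Gamma_{s-1}$ is $\hh_{s-1}^{*\ell}$.

\emph{Proof of (b).} Let $\beta=\|\pi(\omega)\|\in(0,1]$. The positive operator $\pi(\omega^**\omega)^\ell$ has norm $\beta^{2\ell}$. Choose a unit vector $v$ at which its quadratic form is at least $\beta^{2\ell}/2$. As $Z_s$ acts by scalars, $g(x):=|\langle\pi(x)v,v\rangle|$ is a well defined function on $\Gamma_{s-1}$. Since $|(\omega^**\omega)^{*\ell}|\le\hh_s^{*\ell}$, the Cauchy--Schwarz inequality and the induction hypothesis give, for some $\lambda=O(1)$,
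\[
\frac{\beta^{4\ell}}4\le\Bigl(\sum_{x\in\Gamma_{s-1}}\hh_{s-1}^{*\ell}(x)g(x)\Bigr)^2\lesssim\frac{K^{O(1)}}{V_{s-1}}\sum_{x\in\cQ_{s-1}(\lambda)}g(x)^2 .
\]

Fix a word $w=w'i$ of length $s$, so that $z_w=[z_{w'},t_i]$. Put $P=\lceil M^{w'}\rceil$ and $Q=\lceil M_i\rceil$. By Lemma~\ref{l:boxes}(i) and (ii), there is $\lambda'=O(1)$ such that
\[
\cQ_{s-1}(\lambda)\subset z_{w'}^at_i^b\,\cQ_{s-1}(\lambda')\qquad(0\le a<P,\ 0\le b<Q).
\]
We average over $a$ and $b$ and use $|\cQ_{s-1}(\lambda')|\lesssim V_{s-1}$. This produces an element $x$ with
\[
\EE_{0\le a<P}\EE_{0\le b<Q}\,g(z_{w'}^at_i^bx)^2\gtrsim\eta,\qquad\eta:=(\beta/K)^C,
\]
for a suitable $C=O(1)$. Now apply Lemma~\ref{l:heis} to $G_1=\pi(z_{w'})$ and $G_2=\pi(t_i)$, for which $\alpha=\xi(z_w)$. Either $M\lesssim\eta^{-1}$, or there is $q_w\lesssim\eta^{-1}$ with $\dist{q_w\xi(z_w)}\lesssim\eta^{-2}/M^w$.

If the second alternative holds for all $w$, then $q=\prod_wq_w$ shows that $H(\xi)\lesssim\eta^{-O(1)}$. In either case $\min(H(\xi),M)\lesssim(K/\beta)^{O(1)}$, which is (b).

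\emph{Proof of (a).} For finitely supported $f$ on $\Gamma_s$, put $f_\xi(x)=\sum_{z\in Z_s}f(xz)e(\xi(z))$. It belongs to the Hilbert space $\mathcal H_\xi$ of functions $u$ with $u(xz)=e(-\xi(z))u(x)$ and $|u|\in\ell^2(\Gamma_{s-1})$. Left translation defines a unitary representation $\pi_\xi$ on $\mathcal H_\xi$ with central character $\xi$. Plancherel's theorem on $Z_s$ gives $\|f\|_{\ell^2}^2=\int\|f_\xi\|^2\,d\xi$.

For $f=\hh_s^{*\ell}$ we have $|f_\xi|\le\hh_{s-1}^{*\ell}$, so that $\|f_\xi\|^2\lesssim K^{O(1)}/V_{s-1}$. Part (b), applied to $|\omega|$, now gives for each fixed $j$
\[
\bigl\|\hh_s^{*(j+\ell)}\bigr\|_{\ell^2}^2\le\int\|\pi_\xi(|\omega|)\|^{4j}\|f_\xi\|^2\,d\xi
\lesssim_j\frac{K^{4j+O(1)}}{V_{s-1}}\Bigl(M^{-4j\kappa}+\int H(\xi)^{-4j\kappa}\,d\xi\Bigr).
\]
We have $W_s\le M^{O(1)}$, because $M_i\le M^{1/\sigma}$. Together with \eqref{e:measure}, this shows that the last factor is $O(1/W_s)$ for a sufficiently large $j=O(1)$. By the Cauchy--Schwarz inequality, (a) holds with $r_s=2(j+\ell)$.
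\end{proof}

When the central character is nearly trivial, we can lower the step.

\begin{lemma}\label{l:descent}
Let $s\ge2$, and let $\omega$ be supported in $\prod_i[-M_i,M_i]$. Let $\pi$ be a unitary representation of $\Gamma_s$ with central character $\xi$, where $\dist{\xi(z_w)}\le\varepsilon/M^w$ for all $|w|=s$. Then there is a unitary representation $\bar\pi$ of $\Gamma_{s-1}$ such that
\[
\|\pi(\omega)\|\lesssim\|\bar\pi(\omega)\|+\varepsilon\|\omega\|_{\ell^1}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of $\pi$, and let $\bar\pi$ act by left translation on $\ell^2(\Gamma_{s-1};\mathcal H)$. Write $\bar x$ for the image of $x\in\Gamma_s$ in $\Gamma_{s-1}$. Choose $\lambda_0\le\lambda_1=O(1)$ such that $x\cQ_s(\lambda_0)\subset\cQ_s(\lambda_1)$ for all $x$ in the support of $\omega$. Let $\cF_0\subset\cF_1$ be the images of these two boxes in $\Gamma_{s-1}$. By Lemma~\ref{l:boxes}(iv), $|\cF_1|\lesssim|\cF_0|$. Choose a lift $\varsigma(y)\in\cQ_s(\lambda_1)$ of each $y\in\cF_1$.

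For unit vectors $v_0,v_1\in\mathcal H$, define $u_j(y)=\mathbf 1_{\cF_j}(y)\pi(\varsigma(y))^{-1}v_j$. If $x$ lies in the support of $\omega$, then
\[
\langle\bar\pi(\bar x)u_0,u_1\rangle=\sum_{y\in\cF_0}\bigl\langle\pi\bigl(\varsigma(\bar xy)\varsigma(y)^{-1}\bigr)v_0,v_1\bigr\rangle .
\]
Here $\varsigma(\bar xy)\varsigma(y)^{-1}=xz$ with $z\in Z_s\cap\cQ_s(O(1))$. Lemma~\ref{l:boxes}(iii) gives $\dist{\xi(z)}\lesssim\varepsilon$, so the sum equals $|\cF_0|\bigl(\langle\pi(x)v_0,v_1\rangle+O(\varepsilon)\bigr)$. We multiply by $\omega(x)$, sum in $x$, and use $\|u_0\|\|u_1\|\lesssim|\cF_0|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weyl}]
We first record how words behave on progressions. For $m\in\Z^k$ and $q\in\N$, let $g_i=U_1^{m_1}\cdots U_{i-1}^{m_{i-1}}$. Then
\begin{equation}\label{e:prog}
U^{m+qn}=\widetilde U_1^{n_1}\cdots\widetilde U_k^{n_k}\,U^m,\qquad\widetilde U_i:=g_iU_i^qg_i^{-1}.
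\end{equation}

Take $q=q_0$ and $0\le m_i<q_0$. The $\widetilde U_i$ lie in the normal nilpotent subgroup. The function $n\mapsto\omega(m+q_0n)$ is $K$-spread at scale $\bM$, and its Fourier transform is bounded by $\|\widehat\omega\|_\infty$. We may therefore assume that $q_0=1$.

Put $\eta=\|\widehat\omega\|_\infty+M^{-1}$. We have to show that $\|\pi(\omega)\|\lesssim K\eta^\kappa$ for every unitary representation $\pi$ of $\Gamma_s$. We do so by induction on $s$, for all $\sigma$ at once. For $s=1$ it is the spectral theorem. Let $s\ge2$. We may assume that $\eta$ is small, and hence that $M$ is large. The supremum of $\|\pi(\omega)\|$ over all $\pi$ is attained at an irreducible representation, so we may also assume that $\pi$ has a central character $\xi$.

Let $R=\eta^{-\epsilon}\le M^\epsilon$, where $0<\epsilon\le1/10$ will be chosen below. If $H(\xi)>R$, Lemma~\ref{l:flat}(b) finishes the proof. Otherwise \eqref{e:height} holds for some $q\le R$. Put $L_i=\floor{M_i/R^2}$, so that $M^{1/2}\le L_i\le M^{1/\sigma}$, and define
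\[
\Psi(h):=\mathbf 1_{q\Z^k}(h)\prod_{i=1}^k\Bigl(1-\frac{|h_i|}{qL_i}\Bigr)_+,\qquad
\omega_m(n):=\omega(m+qn)\Psi(qn).
\]
Since $\sum_h\Psi(h)=L_1\cdots L_k$, identity \eqref{e:prog} gives
\begin{equation}\label{e:pieces}
\|\pi(\omega)\|\le\frac1{L_1\cdots L_k}\sum_m\|\pi_m(\omega_m)\|,\qquad
\frac1{L_1\cdots L_k}\sum_m\|\omega_m\|_{\ell^1}\le1 .
\end{equation}
Here $\pi_m$ is the representation of $\Gamma_s$ that sends $t_i$ to $\widetilde U_i$, formed from $U_i=\pi(t_i)$. As $qL_i\le M_i$, only $O(M_1\cdots M_k)$ values of $m$ contribute.

We check that the induction hypothesis applies to the pieces. We have $|\omega_m|^{*r}(n)\le|\omega|^{*r}(rm+qn)$, so $\omega_m$ is $K$-spread at scale $\bL=(L_1,\dots,L_k)$, with parameters $M^{1/2}$ and $\sigma/2$. The function $\Psi$ is positive definite and $\Psi(0)=1$, so $\|\widehat{\omega_m}\|_\infty\le\|\widehat\omega\|_\infty$.

A commutator of length $s$ is multilinear in its entries and is unchanged when they are conjugated. Hence $\pi_m$ has central character $q^s\xi$. For $|w|=s$,
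\[
\dist{q^s\xi(z_w)}\le\frac{R^s}{M^w}\le\frac{R^{-s}}{L^w}.
\]
Lemma~\ref{l:descent} at scale $\bL$ and the induction hypothesis now give
\[
\|\pi_m(\omega_m)\|\lesssim K\eta^{\kappa'}+R^{-1}\|\omega_m\|_{\ell^1},
\]
where $\kappa'>0$ does not depend on $\epsilon$. By \eqref{e:pieces}, $\|\pi(\omega)\|\lesssim KR^{2k}\eta^{\kappa'}+R^{-1}$. The choice $\epsilon=\min(1/10,\kappa'/(4k))$ completes the induction.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We work directly on $X$, with $U_if=f\circ T_i$. These operators generate a virtually nilpotent group. Let $\rho_N=\EE_{n\in[N]}\delta_{a(n)}$, a probability measure on $\Z^k$. By \eqref{e:decay}, for a sufficiently large fixed $r$,
\begin{equation}\label{e:moment}
\|\rho_N^{*r}\|_{\ell^2}^2=\int_{\TT^k}|\widehat{\rho_N}(\xi)|^{2r}\,d\xi\lesssim N^{-c_1-\dots-c_k}.
\end{equation}
We will apply Theorem~\ref{t:weyl} with $M_i=2N^{c_i}$, $M=2N^{c_-}$, $\sigma=c_-/c_+$ and $K=O(1)$.

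\subsection{The unweighted averages}

Write $\Phi_L=\EE_{0\le h<L}U_k^h$ for the ergodic averages of $T_k$.

\begin{lemma}\label{l:smoothing}
For integers $1\le L\le N^{c_k}$ we have $\|B_N(I-\Phi_L)\|_{L^2\to L^2}\lesssim(L/N^{c_k})^\kappa$.
\end{lemma}

\begin{proof}
Let $\chi$ be the uniform probability measure on the points $(0,\dots,0,h)$ with $0\le h<L$, and let $\omega=\frac12\rho_N*(\delta_0-\chi)$. Since $U_k$ is the last factor of $U^m$, we have $B_N(I-\Phi_L)=2\sum_m\omega(m)U^m$.

The function $|\omega|$ is dominated by $\frac12\rho_N*(\delta_0+\chi)$, whose Fourier transform is bounded by $|\widehat{\rho_N}|$. So $\omega$ is $O(1)$-spread, by \eqref{e:moment}. By \eqref{e:decay},
\[
|\widehat\omega(\xi)|\lesssim\min(1,L\dist{\xi_k})\bigl((1+N^{c_k}\dist{\xi_k})^{-\delta}+N^{-\delta}\bigr)\lesssim(L/N^{c_k})^\delta+N^{-\delta}.
\]
We apply Theorem~\ref{t:weyl} and note that $N^{-c_k}\le L/N^{c_k}$.
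\end{proof}

\begin{proposition}\label{p:unweighted}
The assertions of Theorem~\ref{t:main} about $B_N$ hold.
\end{proposition}

\begin{proof}
We use induction on $k$. Let $B_N'$ be the averages formed from $T_1,\dots,T_{k-1}$, with $B_N'=I$ if $k=1$. Put
\[
\mathrm Mf:=\sup_L\Phi_L|f|,\qquad \mathrm Bf:=\sup_{j\ge0}B_{2^j}|f|.
\]
Then $\sup_N|B_Nf|\le2\,\mathrm Bf$. The operator $\mathrm M$ is bounded on $L^p$ for $p>1$ by the maximal ergodic theorem.

\emph{Decomposition.} For $i\ge0$ define
\[
\Theta_i:=2\Phi_{2^i}-\Phi_{2^i}^2,\qquad C_i:=2I-\Phi_{2^i}-\Phi_{2^{i+1}},\qquad D_i:=\Phi_{2^i}-\Phi_{2^{i+1}}.
\]
Then $\Theta_0=I$ and $\Theta_i-\Theta_{i+1}=C_iD_i$. We use the square function estimate of Jones, Kaufman, Rosenblatt and Wierdl \cite{JKRW}, which holds on $\Z$ and hence on $X$ by transference:
\begin{equation}\label{e:square}
\Bigl\|\Bigl(\sum_{i\ge0}|D_if|^2\Bigr)^{1/2}\Bigr\|_{L^p}\lesssim\|f\|_{L^p}\qquad(1<p\le2).
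\end{equation}
Let $e_j=\floor{c_kj}$. Each integer equals $e_j$ for $O(1)$ values of $j$. If $0\le h\le2^{c_kj}$, then $|U_k^h\Theta_{e_j}f|\lesssim\mathrm Mf$, and therefore $|B_{2^j}\Theta_{e_j}f|\lesssim B'_{2^j}\mathrm Mf$. We telescope $I=\Theta_{e_j}+\sum_{l=1}^{e_j}C_{e_j-l}D_{e_j-l}$ and obtain, for $f\ge0$,
\begin{equation}\label{e:split}
\mathrm Bf\lesssim\sup_NB_N'\mathrm Mf+\sum_{l\ge1}S_lf,\qquad
S_lf:=\Bigl(\sum_{j:\,e_j\ge l}|B_{2^j}C_{e_j-l}D_{e_j-l}f|^2\Bigr)^{1/2}.
\end{equation}
The first term is bounded on $L^p$ for all $1<p<\infty$, by the induction hypothesis.

\emph{The maximal inequality.} Lemma~\ref{l:smoothing} gives $\|B_{2^j}C_{e_j-l}\|_{L^2\to L^2}\lesssim2^{-\kappa l}$. With \eqref{e:square} this yields
\begin{equation}\label{e:l2}
\|S_lf\|_{L^2}\lesssim2^{-\kappa l}\|f\|_{L^2}.
\end{equation}
So $\mathrm B$ is bounded on $L^2$. It is bounded on $L^\infty$, and hence on $L^p$ for $p\ge2$.

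Suppose that $\mathrm B$ is bounded on $L^u$ for some $1<u\le2$, and define $u_0$ by $1/u_0=(1+1/u)/2$. For any choice of integers $L_j\ge1$, consider the map $(g_j)_j\mapsto(B_{2^j}\Phi_{L_j}g_j)_j$. It is a contraction on $L^1(\ell^1)$. It is bounded on $L^u(\ell^\infty)$, because
\[
\sup_j|B_{2^j}\Phi_{L_j}g_j|\le\mathrm B\,\mathrm M\bigl(\sup_j|g_j|\bigr).
\]
By interpolation it is bounded on $L^{u_0}(\ell^2)$, uniformly in the $L_j$. Since $\Phi_1=I$, it follows from \eqref{e:square} that $S_l$ is bounded on $L^{u_0}$ uniformly in $l$. Interpolating with \eqref{e:l2} and using \eqref{e:split}, we find that $\mathrm B$ is bounded on $L^p$ for $u_0<p\le2$. As $1-1/u_0=(1-1/u)/2$, iteration reaches every $p>1$.

\emph{Convergence.} By the mean ergodic theorem, $L^p$ is the closed span of the $T_k$-invariant functions and the coboundaries $g-U_kg$ with $g\in L^1\cap L^\infty$. In view of the maximal inequality, it suffices to prove almost everywhere convergence for these two classes. Convergence in norm then follows by dominated convergence.

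If $f$ is $T_k$-invariant, then $B_Nf=B_N'f$. This converges to $\PP_1\cdots\PP_{k-1}f=\PP_1\cdots\PP_kf$ by the induction hypothesis.

If $f=g-U_kg=2(I-\Phi_2)g$, then $\PP_kf=0$, and Lemma~\ref{l:smoothing} gives $\|B_Nf\|_{L^2}\lesssim N^{-\kappa}\|g\|_{L^2}$. Thus $B_Nf\to0$ almost everywhere along $N=j^C$, for a large integer $C$. Since $f$ is bounded and $(j+1)^C/j^C\to1$, the full sequence converges to $0$.
\end{proof}

\begin{remark*}
This proof uses only \eqref{e:decay} and the bounds $0\le a_i(n)\le n^{c_i}$. Proposition~\ref{p:unweighted} therefore holds for every sequence $a:\N\to\Z^k$ with these two properties.
\end{remark*}

\subsection{The prime weight}

\begin{lemma}\label{l:weighted}
Let $w:\N\to\mathbb C$ satisfy $|w(n)|\le\log(3n)$, and suppose that \eqref{e:weights} holds for every $A$. Then, for $1<p<\infty$ and $A>0$,
\[
\Bigl\|\sup_{N\ge2}(\log N)^A\bigl|\EE_{n\in[N]}w(n)U^{a(n)}f\bigr|\Bigr\|_{L^p}\lesssim\|f\|_{L^p}.
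\]
\end{lemma}

\begin{proof}
Put $E_N=\EE_{n\in[N]}w(n)U^{a(n)}$. The function $\omega=(\log3N)^{-1}\EE_{n\in[N]}w(n)\delta_{a(n)}$ satisfies $|\omega|\le\rho_N$, so it is $O(1)$-spread. By Theorem~\ref{t:weyl} and \eqref{e:weights}, the norm of $E_N$ on $L^2$ decays faster than any negative power of $\log N$. Its norm on $L^1$ and on $L^\infty$ is at most $\log3N$. By interpolation, $\|E_N\|_{L^p\to L^p}\lesssim_B(\log N)^{-B}$ for every $B$.

Choose $\tau>0$ with $(A+2)\tau<1-1/p$, and let $N_j=\lceil\exp(j^\tau)\rceil$. For $N_j\le N\le N_{j+1}$,
\[
|E_Nf|\le|E_{N_j}f|+\frac{\log3N_{j+1}}{N_j}\sum_{N_j<n\le N_{j+1}}U^{a(n)}|f| .
\]
Since $N_{j+1}-N_j\lesssim_\tau j^{\tau-1}N_j$, it follows that
\[
\Bigl\|\max_{N_j\le N\le N_{j+1}}(\log N)^A|E_Nf|\Bigr\|_{L^p}\lesssim\bigl(j^{(A-B)\tau}+j^{(A+2)\tau-1}\bigr)\|f\|_{L^p}.
\]
For large $B$, the $p$-th powers of these bounds are summable in $j$.
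\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:sums}, Lemma~\ref{l:weighted} applies to $w=\Lambda-1$. It shows that $\sup_{N\ge2}(\log N)|A_Nf-B_Nf|$ has $L^p$ norm $O(\|f\|_{L^p})$. The theorem now follows from Proposition~\ref{p:unweighted}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:primes}]
The contribution of the proper prime powers to $A_N|f|$ has $L^p$ norm $O(N^{-1/2}\|f\|_{L^p})$. Summing over dyadic $N$ and using positivity, we see that it tends to $0$ almost everywhere. Hence, for almost every $x$,
\[
\frac1N\sum_{p_j\le N}(\log p_j)\,U^{a(p_j)}f(x)\to\PP_1\cdots\PP_kf(x).
\]
Partial summation and the prime number theorem give the first assertion. For the second, each $\PP_i$ preserves integrals and constants, and $\PP_ig=\int g\,d\nu$ when $T_i$ is ergodic.
\end{proof}

\section{M\"obius-weighted convergence and final remarks}\label{sec:mobius}

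\begin{proof}[Proof of Theorem~\ref{t:mobius}]
By Proposition~\ref{p:sums}, Lemma~\ref{l:weighted} applies to $w=\mu$ and gives the maximal inequality. Using it with $A+1$ in place of $A$ gives the convergence.
\end{proof}

Theorem~\ref{t:weyl} fails for the free metabelian group on two generators, so nilpotency cannot be weakened to solvability there. To see this, let $q$ be a large prime and $\gamma$ a primitive root modulo $q$. Let $U_1,U_2$ be the permutation operators on $\ell^2(\mathbb F_q)$ of the affine maps $z\mapsto\gamma^{-1}z$ and $z\mapsto1+\gamma(z-1)$. They generate a metabelian group, and $U_1^{m_1}U_2^{m_2}\delta_0=\delta_1$ exactly when $m$ belongs to
\[
E:=\{m\in[0,q-2]^2:\ \gamma^{m_1}+\gamma^{m_2}=1\},\qquad|E|=q-2 .
\]
Let $2\omega$ be the uniform probability measure on $E$ minus the uniform probability measure on $[0,q-2]^2$. The nontrivial Fourier coefficients of $\mathbf 1_E$ on $(\Z/(q-1)\Z)^2$ are Jacobi sums, of modulus at most $\sqrt q$. It follows that $\omega$ is $O(1)$-spread at scale $(q,q)$ with $r=2$. By completion of sums, $\|\widehat\omega\|_\infty\lesssim q^{-1/2}(\log q)^2$. On the other hand,
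\[
\Bigl\langle\sum_m\omega(m)U^m\delta_0,\delta_1\Bigr\rangle=\frac12-O(1/q).
\]

Our results have three limitations. First, we do not treat repeated or integer exponents, where rational frequencies contribute to the limit; in particular, we do not settle the polynomial conjecture of \cite{BL}. Second, we prove a maximal inequality, and not the variational inequality that \cite{Fra26} obtains for $k=1$. Third, the method says nothing about the endpoint $p=1$.

\end{document}
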